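\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=2.8cm,right=2.8cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Claim}[Th]{Claim}
\newtheorem*{Rone}{Theorem \ref{main}}
\newtheorem*{Rtwo}{Corollary \ref{cor rigid}}
\newtheorem*{Rthree}{Corollary \ref{cor class}}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Setting}[Th]{Setting}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Op}{\mathcal O}
\newcommand{\op}{\operatorname{op}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ds}{\delta^*}
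\renewcommand{\epsilon}{\varepsilon}

\title{Quasi-isometric rigidity of Kac--Moody lattices\\ on hyperbolic buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Kac--Moody lattice over a field with at least three elements, whose Weyl group is a cocompact reflection group of a real hyperbolic space. We prove that each of its quasi-isometries is at bounded distance from an automorphism of its twin building. Hence every finitely generated group quasi-isometric to such a lattice is virtually isomorphic to it up to finite kernels.
\end{abstract}

\tableofcontents

\section*{Introduction}

A lattice can remember its origin in more than one sense. Algebraically, an isomorphism between two lattices may be forced to extend to the ambient groups. Geometrically, one asks for a similar conclusion when only a quasi-isometry between word metrics is given. For non-uniform lattices in classical groups, the geometric problem is largely solved: see \cite{Sch95} for rank one Lie groups, \cite{FS96} for Hilbert modular groups, \cite{Esk98} for higher rank, and \cite{Tab00,Wor07} for $S$-arithmetic groups. The best known non-uniform lattices outside this list are the Kac--Moody lattices of R\'emy \cite{Rem99} and Carbone--Garland \cite{CG99}. Caprace and R\'emy established their algebraic rigidity \cite{CR09}. Our purpose is to prove geometric rigidity for those which act on hyperbolic buildings.

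A Kac--Moody group over a finite field, and more generally a group $\Lambda$ with a root group datum whose root groups and torus are finite, acts on a \textit{twin building} $\Delta$. This consists of two locally finite buildings $X_+$ and $X_-$ with the same Weyl group $W$, together with a relation of \textit{opposition} between their chambers. Let $q+1$ be the smallest number of chambers in a panel. For a split Kac--Moody group, $q$ is the order of the field. We call $\Lambda$ a \textit{hyperbolic twin lattice} when
\begin{itemize}[noitemsep]
\item $W$ is generated by the reflections in the facets of a compact Coxeter polytope of $\Hy^n$, for some $n\geq 2$;
\item $q\geq 3$ and $\sum_{w\in W}q^{-\ell(w)}<\infty$, where $\ell$ is the word length.
\end{itemize}
The convergence of this series is the standard condition which makes $\Lambda$, modulo a finite kernel, a lattice in $\Aut(X_+)\times\Aut(X_-)$. It holds as soon as $q$ is at least the number of facets. The examples include the Kac--Moody groups over $\mathbb F_q$, $q\geq3$, whose Weyl group is a cocompact hyperbolic triangle group. For large $q$, these give finitely presented simple groups with property (T) \cite{AM97,DJ02,CR09}. Other examples are the groups of R\'emy--Ronan \cite{RR06} acting on right-angled Fuchsian buildings, and groups built on tetrahedra, dodecahedra or polytopes of higher dimension.

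Caprace and R\'emy began the quasi-isometric study of twin building lattices in \cite{CR10}. They proved that $\Lambda$ is undistorted in $X_+\times X_-$, and used the rank of quasi-flats to obtain infinitely many quasi-isometry classes. Thus $\Lambda$ is quasi-isometric to the set $\Op\subseteq X_+\times X_-$ of pairs of opposite chambers. Wortman's theorem \cite{Wor07} applies to affine examples such as $\mathrm{SL}_3(\mathbb F_q[t,t^{-1}])$. For the buildings themselves, Bourdon--Pajot \cite{BP00} and Xie \cite{Xie06} proved quasi-isometric rigidity in dimension two, provided that there is a cocompact lattice. This does not settle the question for $\Lambda$, since a quasi-isometry of $\Lambda$ is only defined on $\Op$, whose complement contains arbitrarily large balls. To our knowledge, no Kac--Moody lattice of irreducible non-affine type was known to be quasi-isometrically rigid.

In the statements below, isomorphisms of twin buildings may exchange the two halves and may involve an isomorphism of Coxeter systems.

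\begin{Theorem}\label{main}
Let $\Lambda$ and $\Lambda'$ be hyperbolic twin lattices, with twin buildings $\Delta$ and $\Delta'$. For every $L$ there is $C$ such that every $L$-quasi-isometry $\Op\to\Op'$ is at distance at most $C$ from the map induced by an isomorphism $\Delta\to\Delta'$. This isomorphism is unique.
\end{Theorem}

In particular, the quasi-isometry group of $\Lambda$ is $\Aut(\Delta)$, and the image of $\Lambda$ has finite index in it. This identifies all the groups with the large-scale geometry of $\Lambda$.

\begin{Corollary}\label{cor rigid}
Let $\Lambda$ be a hyperbolic twin lattice. Every finitely generated group quasi-isometric to $\Lambda$ is virtually isomorphic to $\Lambda$ up to finite kernels.
\end{Corollary}

It also classifies these lattices among themselves. The Coxeter system and the orders of the root groups, for instance, are quasi-isometry invariants.

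\begin{Corollary}\label{cor class}
Two hyperbolic twin lattices are quasi-isometric if and only if their twin buildings are isomorphic.
\end{Corollary}

We do not treat $q=2$, nor Weyl groups other than those above. The first half of the proof does not require surjectivity, and gives the following statement on embeddings.

\begin{Theorem}\label{split}
Let $\Lambda$ be a hyperbolic twin lattice and let $Y_+,Y_-$ be Gromov hyperbolic geodesic spaces. Let $f:\Op\to Y_+\times Y_-$ be an $L$-quasi-isometric embedding. After possibly exchanging $Y_+$ and $Y_-$, there are quasi-isometric embeddings $f_\pm:X_\pm\to Y_\pm$ such that $f$ is at bounded distance from the restriction of $f_+\times f_-$. All constants depend only on $L$, $\Delta$ and the hyperbolicity constants.
\end{Theorem}

\medbreak
The proof of Theorem~\ref{split} parallels the idea with which Gurieva \cite{Gur26}, building on Kida \cite{Kid09}, handles self measurable embeddings of mapping class groups. An embedding gives too little control on a single cyclic subgroup. She therefore applies it to a product of free groups with as many factors as the target can hold. No room is left, so each factor is sent to exactly one piece of the target. We face a similar lack of symmetry, because a quasi-isometry of $\Lambda$ is merely an embedding of a subset of $X_+\times X_-$ into $X'_+\times X'_-$. Here the maximal number of factors is two. The product $F_2\times F_2$ measurably embeds into $\Lambda$, since it is discrete in the ambient group. We use a quantitative form of this fact: every gallery of $X_+$ which stays opposite to a fixed chamber lies in a product of two trees which stays sublinearly close to $\Op$. By a theorem of Bowditch \cite{Bow18}, each of the two trees is sent to exactly one half of the target, and Theorem~\ref{split} follows.

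The use of random choices to stay close to a non-uniform lattice goes back to Eskin \cite{Esk98}, and the splitting of quasi-isometries of full products is due to Kapovich--Kleiner--Leeb \cite{KKL98}. Related recent works are \cite{HS26}, on products of trees inside distorted groups, and \cite{LYZ26}, on random subsets of products of trees.

The second half of the proof turns the pair $(f_+,f_-)$ into a combinatorial map. We do not use \cite{BP00} or \cite{Xie06}, which is why we need neither a cocompact lattice nor the assumption $n=2$. Following a standard method (see \cite{BKS16}), we replace the image of an apartment by a top-dimensional cycle. The key step, Proposition~\ref{prop twin}, shows that the twinning prevents this cycle from folding, so that twin apartments are sent to twin apartments. Walls are then detected by triples of apartments whose sum is zero modulo $2$.

\paragraph{Structure of the paper.} Section~\ref{sec prelim} contains background on twin buildings and three lemmas on the walls of a reflection group. Section~\ref{sec cycles} is about cycles. In Section~\ref{sec trees}, we construct maximal products of trees and prove Theorem~\ref{split}. Section~\ref{sec rigid} builds the isomorphism of twin buildings. Theorem~\ref{main} and its corollaries are deduced in Section~\ref{sec conclusion}.

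\section{Twin buildings and hyperbolic reflection groups}\label{sec prelim}

\subsection{Twin buildings and their lattices}

We refer to \cite[Chapters~5 and~8]{AB08} for buildings and root group data, and to \cite{DK18} for hyperbolic spaces, asymptotic cones and quasiconformal maps. An $L$-quasi-isometry has multiplicative and additive constants at most $L$. Products of metric spaces carry the sum metric.

\paragraph{Buildings.} Let $(W,S)$ be a Coxeter system, with the metric $d(u,v)=\ell(u^{-1}v)$. We view a building $X$ of type $(W,S)$ as its set of chambers, with Weyl distance $\delta$ and metric $d=\ell\circ\delta$. Consecutive chambers of a \textit{gallery} are adjacent and distinct. A gallery whose type is a reduced word for $w$ joins two chambers at Weyl distance $w$. For every chamber $z$, the map $\delta(z,\cdot):X\to W$ is $1$-Lipschitz and preserves the distance from $z$.

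An \textit{apartment} is a $\delta$-isometric copy of $W$, and a \textit{root} is a half-apartment. Apartments are convex. Between any two of them there is a type-preserving isomorphism which fixes their intersection.

\paragraph{Twinnings.} In a twin building, two chambers $x,y$ of different halves have a \textit{codistance} $\ds(x,y)=\ds(y,x)^{-1}\in W$. They are \textit{opposite} when $\ds(x,y)=1$. We write $\op(y)$ for the set of chambers opposite to $y$. We use the following facts \cite[Section~5.8]{AB08}, in which $y$ is a chamber of one half and the other objects lie in the other half.
\begin{enumerate}[(T1),noitemsep]
\item\label{T1} For every $s$-panel $P$, there is $w$ with $\ell(sw)>\ell(w)$ such that exactly one chamber of $P$ is at codistance $sw$ from $y$, and all the others are at codistance $w$. We call the former \textit{long} and the latter \textit{short}.
\item\label{T2} Let $z_0,\dots,z_k$ be a gallery whose type $s_1\cdots s_k$ is a reduced word for $\ds(z_0,y)$. Then $\ds(z_i,y)=s_{i+1}\cdots s_k$. In particular $z_k\in\op(y)$. We call such a gallery a \textit{descent}.
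\item\label{T3} In a spherical residue of type $J$, the codistances to $y$ form a coset $W_Jw$. The longest element of this coset is attained by a single chamber.
\end{enumerate}
A \textit{twin apartment} is a pair $A=(A_+,A_-)$ of apartments in which each chamber is opposite to exactly one chamber $\bar z$ of the other apartment. The map $z\mapsto\bar z$ is a type-preserving isomorphism, and $\ds(z,y)=\delta(z,\bar y)$ in $A$. Any two chambers lie in a twin apartment, and two opposite chambers $x,y$ lie in a unique one, denoted $A(x,y)$.

The \textit{height} of $(x,y)\in X_+\times X_-$ is $h(x,y)=\ell(\ds(x,y))$. By \ref{T1} and \ref{T2}, it is the distance from $(x,y)$ to $\Op$.

\begin{Lemma}\label{lem common}
Assume that every panel has at least four chambers.
\begin{enumerate}[(i),noitemsep]
\item If $x\in\op(y)\cap\op(y')$, then every word in $S$ is the type of a gallery which starts at $x$ and stays in $\op(y)\cap\op(y')$.
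\item Any two chambers of the same half have a common opposite chamber.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \ref{T1}, a panel which meets $\op(y)$ has just one chamber outside $\op(y)$. So a panel which meets $\op(y)\cap\op(y')$ has at least two chambers in that set, which gives (i). For (ii), choose $y\in\op(x)$ with $w=\ds(x',y)$ as short as possible. If $\ell(wt)<\ell(w)$ for some $t\in S$, a chamber of $\op(x)$ which is $t$-adjacent to $y$ contradicts minimality. Hence $w=1$.
\end{proof}

\paragraph{Lattices.} Let $\Lambda$ be a hyperbolic twin lattice. In both halves, the $s$-panels have $q_s+1$ chambers, with $q_s\geq q$. For a reduced word $w=s_1\cdots s_k$, the product $q_w=q_{s_1}\cdots q_{s_k}$ depends only on $w$. Two points of $\Op$ are \textit{neighbours} if they are at distance $1$.

\begin{Prop}\label{prop lattice}
\begin{enumerate}[(i),noitemsep]
\item The group $\Lambda$ acts transitively on $\Op$ with finite stabilisers, and any two points of $\Op$ are joined by a chain of neighbours.
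\item \cite{CR10} The orbit maps $\Lambda\to\Op$ are quasi-isometries.
\item Two twin apartments containing a chamber $x$ are joined by a finite sequence of twin apartments, in which consecutive terms share a root containing $x$.
\item The stabiliser in $\Aut(\Delta)$ of a point of $\Op$ is finite.
\end{enumerate}
\end{Prop}
\begin{proof}
The stabiliser in $\Lambda$ of the base pair is the torus. The group $\Lambda$ is generated by the torus and by the root groups of the simple roots and of their negatives, and these move the base pair by at most $1$. This gives (i).

Let $A$ be a twin apartment containing $x$. The root groups of the roots of $A$ that contain $x$ generate a group which is transitive on the twin apartments through $x$. Each of them fixes its root pointwise. If $B=u_1\cdots u_kA$ with $u_i$ in these root groups, the sequence $(u_1\cdots u_jA)_j$ gives (iii).

Point (iv) follows from local finiteness and Tits' rigidity theorem \cite[Theorem~5.205]{AB08}: a type-preserving automorphism of a thick twin building which fixes a chamber, all adjacent chambers and an opposite chamber is trivial.
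\end{proof}

\paragraph{Geometric realisation.} Let $K\subseteq\Hy^n$ be the polytope defining $W$. Gluing one copy of $K$ for each chamber of a half $X$ gives a locally finite CAT$(-1)$ complex $|X|$, quasi-isometric to $X$ \cite{GP01}. Its $n$-cells are the chambers and its $(n-1)$-cells are the panels. Apartments are convex copies of $\Hy^n$. An apartment, or a root, is the union of the geodesics with both endpoints in its ideal boundary. It is therefore determined by this boundary.

\subsection{Walls of a reflection group}

We identify $w\in W$ with the tile $wK$. The \textit{walls} are the fixed hyperplanes of the reflections of $W$. The wall between $w$ and $wt$, for $t\in S$, is that of $wtw^{-1}$. If $(W',S')$ is another such group, an \textit{isomorphism of tessellations} is a map $u\mapsto w'\theta(u)$, where $w'\in W'$ and $\theta$ is an isomorphism of Coxeter systems. It sends walls to walls and extends to the ideal boundary.

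\begin{Lemma}\label{lem regions}
Let $\mathcal H$ be a finite set of walls, and let $D$ be an unbounded component of the complement of their union. Then $D$ is not contained in a bounded neighbourhood of a hyperplane.
\end{Lemma}
\begin{proof}
Use the upper half-space model, with $\infty$ an ideal point of $D$. The reflections in the vertical walls of $\mathcal H$ generate a discrete group preserving horospheres. It is finite because $W$ has no parabolic element. So these walls contain a common vertical line. The other walls of $\mathcal H$ lie in a Euclidean ball $B$. Thus $D$ contains $(V\times\R_{>0})\setminus B$ for some nonempty open cone $V\subseteq\R^{n-1}$, and the ideal boundary of $D$ has nonempty interior.
\end{proof}

\begin{Lemma}\label{lem unique}
Two isomorphisms of tessellations whose boundary maps agree on a nonempty open set are equal.
\end{Lemma}
\begin{proof}
Let $g$ be an automorphism which fixes pointwise an open set $U\neq\varnothing$ of the boundary. Choose a loxodromic $u\in W$ whose attracting point is in $U$ and whose repelling point is not in the boundary of any wall of $K$. For large $k$, the walls of $u^kK$ all have their boundary in $U$. Then $g$ preserves each of these walls and each of its sides. So $g$ fixes the tile $u^kK$ and the adjacent tiles, and $g$ is trivial.
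\end{proof}

The next lemma is a case of pattern rigidity, in the sense of Schwartz \cite{Sch97} and Biswas--Mj \cite{BM12}. We include a proof, which for $n\geq3$ is Schwartz's zooming argument.

\begin{Lemma}\label{lem pattern}
Let $W,W'$ be cocompact reflection groups of $\Hy^n$, $n\geq2$. Let $\varphi$ be the boundary map of a quasi-isometry of $\Hy^n$. Assume that $\varphi$ induces a bijection from the boundaries of walls of $W$ to the boundaries of walls of $W'$. Then $\varphi$ is the boundary map of an isomorphism of tessellations.
\end{Lemma}
\begin{proof}
\textbf{Case 1: $n\geq3$.} Take upper half-space coordinates with $\varphi(\infty)=\infty$. The map $\varphi$ is quasiconformal, so it has an invertible derivative at almost every $\xi\in\R^{n-1}$. No ideal point lies in the boundary of all the walls of $K$. By compactness, the tile containing $(\xi,t)$ therefore has a wall whose boundary stays uniformly far from $\infty$, as seen from $(\xi,t)$. This boundary is a round sphere of radius comparable to $t$, at distance $O(t)$ from $\xi$. Its image is a round sphere. Rescaling and letting $t\to0$, we see that the derivative at $\xi$ sends a round sphere to a round sphere, so it is a similarity. Hence $\varphi$ is $1$-quasiconformal, and extends to an isometry of $\Hy^n$. This isometry sends walls to walls, and thus tiles to tiles.

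\medbreak
\textbf{Case 2: $n=2$.} Let $r\in W$ be the reflection in a wall $M$ with endpoints $\xi^\pm$. Let $r'\in W'$ be the reflection in the wall with endpoints $\varphi(\xi^\pm)$. The homeomorphism $k=r\varphi^{-1}r'\varphi$ of the circle preserves the orientation, fixes $\xi^\pm$ and permutes the pairs of endpoints of walls. It satisfies $rkr^{-1}=k^{-1}$.

Distinct walls have distinct endpoints, and the walls crossing $M$ form finitely many orbits under a translation along $M$. On each of the two arcs bounded by $\xi^\pm$, their endpoints thus form a bi-infinite sequence going from $\xi^-$ to $\xi^+$. The map $k$ shifts these two sequences by integers $c_1$ and $c_2$. If one endpoint of a wall crossing $M$ tends to $\xi^+$ or $\xi^-$, so does the other. Hence $c_1$ and $c_2$ have the same sign. On the other hand, $rkr^{-1}=k^{-1}$ gives $c_2=-c_1$. So $k$ fixes the endpoints of all the walls crossing $M$.

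If $k$ fixes the endpoints of two crossing walls $N$ and $N'$, it shifts the walls crossing $N$ by zero. The union of the walls is connected, so $k$ fixes all their endpoints. These are dense, so $k$ is the identity.

Consequently, conjugation by $\varphi$ is an isomorphism $\theta:W\to W'$. By Charney--Davis \cite{CD00}, in a Coxeter group acting effectively, properly and cocompactly on a contractible manifold, any two Coxeter generating sets are conjugate. Write $\theta(S)=w'S'w'^{-1}$. Then $u\mapsto\theta(u)w'$ is an isomorphism of tessellations. Its boundary map and $\varphi$ are both $\theta$-equivariant, so they agree on attracting fixed points, and hence everywhere.
\end{proof}

\section{Cycles in hyperbolic buildings}\label{sec cycles}

In this section, $X$ and $X'$ are halves of twin buildings of hyperbolic twin lattices, of dimensions $n$ and $n'$.

\begin{Def}
A \textit{cycle} of $X$ is a set of chambers which meets every panel in an even number of chambers. The sum of two cycles is their symmetric difference.
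\end{Def}

The group of cycles is the locally finite homology group $H_n^{\mathrm{lf}}(|X|;\Z/2)$. Apartments are cycles. Starting from any chamber of a cycle, one can follow a gallery of any prescribed type without leaving the cycle.

\begin{Lemma}\label{lem push}
If $\varphi:X\to X'$ is an $L$-quasi-isometry, then $n=n'$, and $\varphi$ induces an isomorphism $\varphi_*$ between the groups of cycles. A quasi-inverse of $\varphi$ induces $\varphi_*^{-1}$. The Hausdorff distance between $\varphi(\Sigma)$ and $\varphi_*\Sigma$ is bounded in terms of $L$, $X$ and $X'$.
\end{Lemma}
\begin{proof}
The complexes $|X|$ and $|X'|$ are uniformly contractible and have bounded geometry. So $\varphi$ and a quasi-inverse $\psi$ are at bounded distance from cellular maps, whose composites are homotopic to the identity through bounded homotopies. They induce inverse isomorphisms in locally finite homology, which gives $n=n'$. In the top dimension a class contains a single cycle. Thus $\varphi_*\Sigma$ lies in a bounded neighbourhood of $\varphi(\Sigma)$, and $\Sigma=\psi_*\varphi_*\Sigma$ lies in a bounded neighbourhood of $\psi(\varphi_*\Sigma)$.
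\end{proof}

\begin{Lemma}\label{lem descent}
Let $\Sigma$ be a cycle and let $y$ be a chamber of the other half. Every $z\in\Sigma$ is at distance $\ell(\ds(z,y))$ from $\Sigma\cap\op(y)$. In particular, two cycles with the same intersection with $\op(y)$ are equal.
\end{Lemma}
\begin{proof}
Follow a descent from $z$ inside $\Sigma$. For the second assertion, apply the first one to the sum of the two cycles.
\end{proof}

\begin{Lemma}\label{lem triple}
Let $A,B,D$ be apartments of $X$ with $A+B+D=0$. Then $A\cap B$ and $A\cap D$ are complementary roots of $A$. The wall $M$ between them satisfies $\partial M=\partial A\cap\partial B\cap\partial D$.
\end{Lemma}
\begin{proof}
The convex sets $A\cap B$ and $A\cap D$ partition $A$. Neither is empty, since for instance $A\subseteq D$ would give $A=D$ and $B=\varnothing$. Choose adjacent chambers $z'\in A\cap B$ and $z\in A\cap D$, and let $M$ be the wall of $A$ between them. A chamber $u$ on the side of $z'$ is joined to $z$ by a minimal gallery through $z'$. So $u\notin D$ by convexity. The same holds on the other side, which proves the first assertion and shows that $M$ lies in all three apartments.

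Let $\xi$ be in the three boundaries. The ray from a point of $M$ to $\xi$ lies in $|A|\cap|B|\cap|D|$. Suppose that it contains a point $p\notin M$, say on the side of $A\cap B$. The chambers of $A$ containing $p$ are then all in $B$. As $A$ and $B$ have equally many chambers containing $p$, no chamber of $A+B=D$ contains $p$. This is absurd, so $\xi\in\partial M$.
\end{proof}

\begin{Lemma}\label{lem walls}
Let $A$ be a twin apartment and let $M$ be a wall of $A_+$. There are twin apartments $B$ and $D$ such that $A_++B_++D_+=0$ and $\partial M=\partial A_+\cap\partial B_+\cap\partial D_+$.
\end{Lemma}
\begin{proof}
Let $z,z'\in A_+$ be $s$-adjacent across $M$, and let $y,y'\in A_-$ be their opposites. In the panel $P$ of $z$ and $z'$, the long chamber is $z'$ for $y$, and it is $z$ for $y'$. A third chamber $z''\in P$ is thus opposite to both $y$ and $y'$. Set $B=A(z'',y)$ and $D=A(z'',y')$. Then $B_+\cap P=\{z',z''\}$ and $D_+\cap P=\{z,z''\}$.

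We have $A_+\cap\op(y)=\{z\}$ and $B_+\cap\op(y)=\{z''\}$. If $u\in D_+\cap\op(y)$, then $\delta(u,z'')=\ds(u,y')\in\{1,s\}$ by \ref{T1}. Hence $D_+\cap\op(y)=\{z,z''\}$. By Lemma~\ref{lem descent}, $D_+=A_++B_+$. The wall given by Lemma~\ref{lem triple} separates $z$ from $z'$, so it is $M$.
\end{proof}

\section{Maximal products of trees}\label{sec trees}

\subsection{Products of trees near the lattice}

The weights $q_w^{-1}$ are those of the Haar measure on the quotient by $\Lambda$. The next lemma uses their invariance.

\begin{Lemma}\label{lem random}
There are $C,c>0$ with the following property. Let $(x,y)\in\Op$ and let $t_1\cdots t_k$ be any word in $S$. Let $y=y_0,\dots,y_k$ be the random gallery in which $y_i$ is chosen uniformly among the chambers $t_i$-adjacent to $y_{i-1}$. Then $\mathbb P(h(x,y_k)\geq j)\leq Ce^{-cj}$ for all $j$.
\end{Lemma}
\begin{proof}
Let $\pi_i$ be the law of $\ds(x,y_i)$ and let $t=t_{i+1}$. If $\ell(wt)>\ell(w)$, then \ref{T1} gives
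\[\pi_{i+1}(wt)=\frac{\pi_i(w)}{q_t},\qquad \pi_{i+1}(w)=\Big(1-\frac1{q_t}\Big)\pi_i(w)+\pi_i(wt).\]
The function $w\mapsto q_w^{-1}$ is a constant solution of this recursion, and it dominates $\pi_0$. Hence $\pi_k(w)\leq q_w^{-1}\leq q^{-\ell(w)}$. The sequence $q^{-j}\#\{w\mid\ell(w)=j\}$ is submultiplicative and summable, so it decays exponentially.
\end{proof}

Fix $a,b\in W$ generating a quasi-isometrically embedded free group of rank two. For $m\geq1$, call $a^{\pm m},b^{\pm m}$ the \textit{blocks}, and choose a reduced word in $S$ for each of them. Their lengths are comparable to $m$. The Gromov product at $1$ of two distinct blocks is bounded independently of $m$.

\begin{Def}
An \textit{$(m,N)$-tree} rooted at a chamber $z$ consists of the following.
\begin{itemize}[noitemsep]
\item For each freely reduced word $v$ of length at most $N$ in the blocks, a chamber $z_v$, called a \textit{junction}, with $z_\varnothing=z$.
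\item Whenever $v$ is obtained from $v'$ by appending a block, a gallery from $z_{v'}$ to $z_v$ whose type is the word chosen for this block.
\end{itemize}
\end{Def}

Such a tree has $O(m3^N)$ chambers. The map $\delta(z_v,\cdot)$ sends the junctions next to $z_v$ to distinct blocks. Since it is $1$-Lipschitz, their Gromov products at $z_v$ are uniformly bounded. By the local-to-global principle in hyperbolic spaces, for large $m$ the paths without backtracking in an $(m,N)$-tree are uniform quasi-geodesics.

An $\R$-tree is \textit{furry} if each of its points has valence at least three. We fix a non-principal ultrafilter for all ultralimits.

\begin{Prop}\label{prop product}
Let $R_k\to\infty$ and $(x_k,y_k)\in\Op$. Let $\gamma_k^+,\gamma_k^-$ be galleries of length at most $R_k$ in $\op(y_k)$, starting at $x_k$. There are sets $E_k\subseteq\op(y_k)$ containing $\gamma_k^+\cup\gamma_k^-$, and sets $E_k'\subseteq X_-$ containing $y_k$, such that:
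\begin{enumerate}[(i),noitemsep]
\item $h=O(\sqrt{R_k})$ on $E_k\times E_k'$;
\item the ultralimits of $(E_k,x_k,d/R_k)$ and $(E'_k,y_k,d/R_k)$ are complete furry $\R$-trees.
\end{enumerate}
\end{Prop}
\begin{proof}
Set $m_k=\lfloor R_k^{2/3}\rfloor$ and $N_k=\lfloor R_k^{1/2}\rfloor$. At every chamber of $\gamma_k^+\cup\gamma_k^-$, attach an $(m_k,N_k)$-tree contained in $\op(y_k)$. This is possible by Lemma~\ref{lem common}. Let $E_k$ be the union of these trees. Let $E_k'$ be an $(m_k,N_k)$-tree rooted at $y_k$, all of whose steps are chosen uniformly at random.

There is a constant $C_1$ such that $E_k\times E_k'$ has at most $\exp(C_1\sqrt{R_k})$ elements. Lemma~\ref{lem random} applies to each of them. By a union bound, the probability that one of them has height at least $C_2\sqrt{R_k}$ is at most $C\exp((C_1-cC_2)\sqrt{R_k})$. For $C_2$ large this is less than $1$, which gives (i).

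The ultralimit $T$ of the sets $E_k$ is closed in an asymptotic cone of $X_+$, which is a complete $\R$-tree. Let $z_k\in E_k$ be at distance $O(R_k)$ from $x_k$. It is joined to $x_k$ by a gallery of length $O(R_k)$ in $E_k$, so $T$ is path-connected, and is a subtree. Moreover, $z_k$ is at distance $O(m_k)=o(R_k)$ from a junction of depth $O(R_k/m_k)=o(N_k)$. Three branches of length at least a constant times $m_kN_k$ leave this junction, and any two of them form a uniform quasi-geodesic. As $m_kN_k/R_k\to\infty$, the limit of $z_k$ has valence at least three in $T$. The same proof applies to $E'_k$.
\end{proof}

\subsection{Maximal products through an embedding}

A product of two trees leaves no room in a product of two trees, in the following sense.

\begin{Prop}[Bowditch]\label{prop bowditch}
Let $T,T'$ be complete furry $\R$-trees and let $Z_+,Z_-$ be complete $\R$-trees. Let $\Phi:T\times T'\to Z_+\times Z_-$ be a bi-Lipschitz embedding. Then one coordinate of $\Phi$ factors through $T$ and the other factors through $T'$.
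\end{Prop}
\begin{proof}
Bowditch proves in \cite[Section~4]{Bow18} that a continuous injective map with closed image, from a product of $r$ furry $\R$-trees to a complete median metric space of rank $r$, is a median homomorphism. So each coordinate $\Phi_\pm$ is a median homomorphism to a tree. Such a map collapses a side of a rectangle $\{a,a'\}\times\{b,b'\}$ if and only if it collapses the opposite side. It always collapses at least one side. Hence, if $\Phi_\pm(a,b)\neq\Phi_\pm(a',b)$ for some $a,a',b$, then $\Phi_\pm$ factors through $T$. Otherwise it factors through $T'$. By injectivity, both cases occur.
\end{proof}

In the rest of this section, $f=(p_+,p_-):\Op\to Y_+\times Y_-$ is as in Theorem~\ref{split}. Constants depend only on $L$, $\Delta$ and the hyperbolicity constants. We set $\epsilon=1/(10L)$. Given $R$, we say that $(x,y)\in\Op$ \textit{has sign} $\sigma\in\{+,-\}$ if
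\[d\big(p_\sigma(x,y),p_\sigma(x',y)\big)\leq\epsilon R\]
for every $x'$ joined to $x$ by a gallery of length at most $R$ in $\op(y)$.

\begin{Lemma}\label{lem sign}
If the integer $R$ is large enough, all the points of $\Op$ have a common sign.
\end{Lemma}
\begin{proof}
We first show that every point has a sign. Otherwise there are $R_k\to\infty$, maps $f_k$ with the same constants, and points $(x_k,y_k)$ with no sign for $R_k$. For each $\sigma$, let $\gamma_k^\sigma$ be a gallery which witnesses the failure of the sign $\sigma$. Let $E_k,E'_k$ be given by Proposition~\ref{prop product}, with ultralimits $T,T'$. Send each point of $E_k\times E_k'$ to a nearest point of $\Op$ and apply $f_k$. The first operation moves points by $o(R_k)$, and does not move $E_k\times\{y_k\}$. In the limit we obtain a bi-Lipschitz embedding of $T\times T'$ into a product of two complete $\R$-trees. Neither of its coordinates is constant on $T\times\{\lim y_k\}$. This contradicts Proposition~\ref{prop bowditch}.

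Now let $(x,y)$ and $(\hat x,\hat y)$ be equal or neighbours, and assume that they have opposite signs. By Lemma~\ref{lem common}, there is a minimal gallery of length $R-1$ in $\op(y)\cap\op(\hat y)$ from $x$ to some $x'$. Then $x'$ is also joined to $\hat x$ by a gallery of length at most $R$ in $\op(\hat y)$. The two signs bound the two coordinates, and we get
\[\frac{R-1}L-L\leq d\big(f(x,y),f(x',y)\big)\leq 2\epsilon R+4L.\]
This fails for large $R$. We conclude by Proposition~\ref{prop lattice}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{split}]
Fix $R$ as in Lemma~\ref{lem sign}, and name the factors so that the common sign is $-$. Suppose that $u,v$ are joined by a gallery of length $k$ in $\op(y)$. Cutting it into pieces of length at most $R$ gives $d(p_-(u,y),p_-(v,y))\leq\epsilon(k+R)$. Therefore
\begin{equation}\label{lower}
d\big(p_+(u,y),p_+(v,y)\big)\geq\frac{d(u,v)}L-L-\epsilon(k+R).
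\end{equation}

\textbf{Step 1: $p_+$ coarsely depends only on the first coordinate.} Fix three geodesic rays of $W$ from $1$ to distinct ideal points. Let $y,y'\in\op(x)$. By Lemma~\ref{lem common}, there are three infinite galleries of these types in $\op(y)\cap\op(y')$, starting at $x$. Let $\tau$ be their union. Since $\delta(x,\cdot)$ is $1$-Lipschitz, any $u,v\in\tau$ are joined in $\tau$ by a gallery of length $d(u,v)+O(1)$. By \eqref{lower}, the maps $p_+(\cdot,y)$ and $p_+(\cdot,y')$ are uniform quasi-isometric embeddings of the tripod $\tau$ into $Y_+$. They are at finite distance from each other, so they have the same three ideal endpoints. The centre of an ideal triangle is well defined up to a uniform error. Hence $d(p_+(x,y),p_+(x,y'))$ is uniformly bounded.

\medbreak
\textbf{Step 2: the maps $f_\pm$.} Exchanging the roles of $X_+$ and $X_-$, we find that one coordinate of $f$ coarsely depends only on $y$. By \eqref{lower} it is not $p_+$, so it is $p_-$. Choose maps $f_\pm$ such that $f_+(x)$ and $f_-(y)$ are uniformly close to $p_+(x,y)$ and $p_-(x,y)$, for all $(x,y)\in\Op$. Any $x,x'\in X_+$ have a common opposite $y$ by Lemma~\ref{lem common}. Then $d(f_+(x),f_+(x'))$ equals $d(f(x,y),f(x',y))$ up to a uniform error. So $f_+$ is a quasi-isometric embedding, and so is $f_-$.
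\end{proof}

\section{Rigidity of quasi-isometries of hyperbolic twin lattices}\label{sec rigid}

\begin{Setting}\label{setting}
We fix two hyperbolic twin lattices, with twin buildings $\Delta,\Delta'$, and an $L$-quasi-isometry $f:\Op\to\Op'$. Constants depend only on $L$, $\Delta$ and $\Delta'$. After naming the halves of $\Delta'$ suitably, Theorem~\ref{split} provides maps $f_\pm:X_\pm\to X'_\pm$. They are quasi-isometries, because every chamber of $\Delta'$ has an opposite. The product $f_+\times f_-$ sends $\Op$ within bounded Hausdorff distance of $\Op'$. As the height is the distance to these sets, there is $C$ such that
\begin{equation*}\tag{$\bigstar$}\label{star}
h(x,y)/C-C\leq h\big(f_+(x),f_-(y)\big)\leq C\,h(x,y)+C
\end{equation*}
for all $(x,y)\in X_+\times X_-$.
\end{Setting}

\paragraph{Structure of the proof.} The goal of this section is Theorem~\ref{thm iso}. In Section~\ref{sec twin}, we show that twin apartments are sent to twin apartments. In Section~\ref{sec walls}, we find an isomorphism close to $f_\pm$ on each of them. These isomorphisms are glued in Section~\ref{sec glue}. Only \eqref{star} is used, so all the statements apply equally to quasi-inverses of $f_\pm$.

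\subsection{Twin apartments through a quasi-isometry}\label{sec twin}

\begin{Prop}\label{prop twin}
Under Setting~\ref{setting}, let $A$ be a twin apartment of $\Delta$, and let $\Sigma_\pm=(f_\pm)_*A_\pm$. Then $(\Sigma_+,\Sigma_-)$ is a twin apartment of $\Delta'$.
\end{Prop}
\begin{proof}
In this proof $(W,S)$ denotes the type of $\Delta'$. On $A_+\times A_-$ we have $h(x,y)=d(x,\bar y)$. By \eqref{star} and Lemma~\ref{lem push}, there is therefore $C_0$ such that
\begin{equation}\label{diam}
\operatorname{diam}\big(\Sigma_\pm\cap\op(y)\big)\leq C_0\qquad\text{for every }y\in\Sigma_\mp.
\end{equation}
A \textit{fold} is a triple $(z,z',y)$, where $z\neq z'$ are chambers of $\Sigma_\pm$ in a common panel, $y\in\Sigma_\mp$, and $\ds(z,y)=\ds(z',y)$. We call this common value the \textit{codistance} of the fold. The \textit{type} of the fold is the type of the panel.

\begin{Claim}\label{claim near}
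A fold of type $s$ and codistance $w$ satisfies $\ell(w^{-1}sw)\leq C_0$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{claim near}]
Both $z$ and $z'$ are short, so $\ell(sw)>\ell(w)$. Follow descents from $z$ and $z'$ inside their cycle, ending at $z_0,z_0'\in\op(y)$. Then $\delta(z,z_0)=w$ and $\delta(z,z_0')=sw$. Since $\delta(z,\cdot)$ is $1$-Lipschitz, \eqref{diam} gives $d(w,sw)\leq d(z_0,z_0')\leq C_0$.
\end{proof}

\begin{Claim}\label{claim bounded}
There is $C_1$ such that the codistance of every fold has length at most $C_1$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{claim bounded}]
Let $\mathcal H$ be the finite set of walls whose reflections have length at most $C_0$. Let $(z,z',y)$ be a fold of type $s$ and codistance $w$, say with $y\in\Sigma_-$. Let $t\in S$ be such that the wall between $w$ and $wt$ is not in $\mathcal H$, that is, $\ell(wtw^{-1})>C_0$. Choose $y'\in\Sigma_-$ which is $t$-adjacent to $y$.

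By \ref{T1}, $\ds(z,y')\in\{w,wt\}$. If it were $w$, then $(y,y',z)$ would be a fold of type $t$ and codistance $w^{-1}$, against Claim~\ref{claim near}. So $\ds(z,y')=wt$, and in the same way $\ds(z',y')=wt$. Thus $(z,z',y')$ is a fold of type $s$ and codistance $wt$.

Let $D$ be the component of $\Hy^n\setminus\bigcup\mathcal H$ which contains the interior of the tile $w$. Its tiles are connected by galleries crossing no wall of $\mathcal H$. So each of them is the codistance of a fold of type $s$. By Claim~\ref{claim near}, $D$ lies in a bounded neighbourhood of the wall of $s$. By Lemma~\ref{lem regions}, $D$ is bounded. There are finitely many components, and the claim follows.
\end{proof}

\begin{Claim}\label{claim apartment}
The cycles $\Sigma_+$ and $\Sigma_-$ are apartments.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{claim apartment}]
We treat $\Sigma_+$. Let $z\in\Sigma_+$. The cycle $\Sigma_-$ is unbounded, so by \eqref{diam} and Lemma~\ref{lem descent}, there are chambers $y\in\Sigma_-$ with $h(z,y)$ arbitrarily large. Choose $y$ such that $h(\cdot,y)>C_1$ on all the spherical residues containing $z$. By Claim~\ref{claim bounded}, no panel of these residues has two short chambers in $\Sigma_+$. So each such panel which meets $\Sigma_+$ contains exactly one long and one short chamber of $\Sigma_+$. As $z$ was arbitrary, each $s\in S$ defines an involution $z\mapsto z\cdot s$ of $\Sigma_+$.

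Let $s\neq t$ be such that $st$ has finite order $m$. Apply $s$ and $t$ alternately to $z$, obtaining $z=z_0,z_1,z_2,\dots$ Each step multiplies the codistance to $y$ on the left by the letter applied. So these codistances run through a whole coset of $\langle s,t\rangle$, with period $2m$. By \ref{T3}, $z_j=z_{j+2m}$ at an index $j$ where the codistance is longest. Undoing the involutions gives $z_{2m}=z_0$. Hence $W$ acts on $\Sigma_+$ on the right. Reduced words give $\delta(z\cdot u,z\cdot v)=u^{-1}v$, so each orbit is an apartment.

Let $B,B'$ be two orbits. By Lemma~\ref{lem descent}, each $z\in B$ is opposite to some $y\in\Sigma_-$, and $B'$ meets $\op(y)$. By \eqref{diam}, $z$ is within $C_0$ of $B'$. The two apartments thus have the same ideal boundary, and $B=B'$.
\end{proof}

Finally, fix $y\in\Sigma_-$ and $z\in\Sigma_+$. For $u\in W$, set $c(u)=u\,\ds(z\cdot u,y)$. We have $c(us)=c(u)$ unless $(z\cdot u,z\cdot us,y)$ is a fold. By Claim~\ref{claim bounded}, Lemma~\ref{lem descent} and \eqref{diam}, this happens for only finitely many $u$. The group $W$ is one-ended, so $c$ is equal to a constant $c_0$ outside a finite set.

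Let $u\in W$. As $W$ has no longest element, a geodesic from $c_0$ to $u$ extends to some $u'$ outside this finite set. Then $\ds(z\cdot u',y)=u'^{-1}c_0$. Going back along the geodesic gives a descent from $z\cdot u'$ through $z\cdot u$. By \ref{T2}, $\ds(z\cdot u,y)=u^{-1}c_0$. So $z\cdot c_0$ is the only chamber of $\Sigma_+$ opposite to $y$. The same holds with the halves exchanged, and $(\Sigma_+,\Sigma_-)$ is a twin apartment.
\end{proof}

We write $F(A)=(\Sigma_+,\Sigma_-)$. By Lemma~\ref{lem push}, $F$ is a bijection from the twin apartments of $\Delta$ to those of $\Delta'$, and the boundary homeomorphism $\partial f_\pm$ sends $\partial A_\pm$ onto $\partial F(A)_\pm$.

\subsection{Walls through a quasi-isometry}\label{sec walls}

\begin{Prop}\label{prop local}
Under Setting~\ref{setting}, let $A$ be a twin apartment of $\Delta$. There is a unique isomorphism of tessellations $g_A^\pm:A_\pm\to F(A)_\pm$ whose boundary map is the restriction of $\partial f_\pm$. It is at uniformly bounded distance from $f_\pm|_{A_\pm}$. Moreover, $(g_A^+,g_A^-)$ sends opposite chambers to opposite chambers.
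\end{Prop}
\begin{proof}
Let $M$ be a wall of $A_+$, and let $B,D$ be given by Lemma~\ref{lem walls}. Since $(f_+)_*$ is additive, $F(A)_++F(B)_++F(D)_+=0$. The image of $\partial M$ under $\partial f_+$ is the intersection of the boundaries of these three apartments. By Lemma~\ref{lem triple}, it is the boundary of a wall of $F(A)_+$. The same holds for a quasi-inverse, so $\partial f_+$ induces a bijection between boundaries of walls. Lemmas~\ref{lem pattern} and~\ref{lem unique} give $g_A^+$, and likewise $g_A^-$.

Every chamber of $A_\pm$ is uniformly close to the centre of an ideal triangle of $A_\pm$. The maps $g_A^\pm$ and $f_\pm|_{A_\pm}$ are uniform quasi-isometric embeddings with the same boundary values, so they are uniformly close. By \eqref{star}, the height of $(g_A^+(x),g_A^-(\bar x))$ is then bounded for $x\in A_+$. This height is the distance in $F(A)_+$ between $g_A^+(x)$ and the opposite of $g_A^-(\bar x)$. These two chambers depend on $x$ through isomorphisms of tessellations, so they are equal by Lemma~\ref{lem unique}.
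\end{proof}

\subsection{From twin apartments to the twin building}\label{sec glue}

\begin{Th}\label{thm iso}
Under Setting~\ref{setting}, there is an isomorphism $(g_+,g_-):\Delta\to\Delta'$ such that $g_\pm$ is at uniformly bounded distance from $f_\pm$.
\end{Th}
\begin{proof}
\textbf{Step 1: twin apartments sharing a root.} Suppose that $A_+$ and $B_+$ share a root $\beta$. The root $g_A^+(\beta)$ has boundary $\partial f_+(\partial\beta)$, which is contained in $\partial F(B)_+$. So $g_A^+(\beta)\subseteq F(A)_+\cap F(B)_+$. Let $\iota:A_+\to B_+$ and $\iota':F(A)_+\to F(B)_+$ be the type-preserving isomorphisms fixing the intersections. The boundary maps of $\iota'g_A^+$ and $g_B^+\iota$ both agree with $\partial f_+$ on $\partial\beta$. By Lemma~\ref{lem unique}, $\iota'g_A^+=g_B^+\iota$. Hence $g_A^+$ and $g_B^+$ agree on $\beta$, and they induce the same isomorphism of Coxeter systems. The same holds in the negative half.

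\medbreak
\textbf{Step 2: definition of $g_\pm$.} For $x\in X_\pm$, choose a twin apartment $A$ containing $x$ and set $g_\pm(x)=g_A^\pm(x)$. By Step~1 and Proposition~\ref{prop lattice}(iii), this does not depend on $A$. The isomorphism of Coxeter systems induced by $g_A^\pm$ is the same for twin apartments which share a chamber. Any two chambers lie in a twin apartment, so it is the same for all of them. It is also the same in both halves, because $(g_A^+,g_A^-)$ preserves opposition. Call it $\theta$.

\medbreak
\textbf{Step 3: conclusion.} Given two chambers of $\Delta$, compute in a twin apartment containing both. We find that $(g_+,g_-)$ transforms their Weyl distance, or their codistance, by $\theta$. In particular it is injective. It is surjective because $F$ is. The bound on the distance to $f_\pm$ comes from Proposition~\ref{prop local}.
\end{proof}

\section{Conclusion}\label{sec conclusion}

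We now recall the statements of the introduction and finish their proofs.

\begin{Rone}
Let $\Lambda$ and $\Lambda'$ be hyperbolic twin lattices, with twin buildings $\Delta$ and $\Delta'$. For every $L$ there is $C$ such that every $L$-quasi-isometry $\Op\to\Op'$ is at distance at most $C$ from the map induced by an isomorphism $\Delta\to\Delta'$. This isomorphism is unique.
\end{Rone}
\begin{proof}
Existence follows from Theorems~\ref{split} and~\ref{thm iso}. For uniqueness, let $g\in\Aut(\Delta)$ move the points of $\Op$ by a bounded amount. The sets $\op(y)$ are unbounded, so $g$ cannot exchange the two halves. It therefore moves the chambers of each half by a bounded amount, and acts trivially on the ideal boundaries. So it preserves every apartment, and it is trivial by Lemma~\ref{lem unique}.
\end{proof}

By Proposition~\ref{prop lattice}, $\Aut(\Delta)$ acts properly on the locally finite space $\Op$. Any group which acts properly and coboundedly on $\Op$ through $\Aut(\Delta)$ thus maps to $\Aut(\Delta)$ with finite kernel and with image of finite index. This applies to $\Lambda$.

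\begin{Rtwo}
Let $\Lambda$ be a hyperbolic twin lattice. Every finitely generated group quasi-isometric to $\Lambda$ is virtually isomorphic to $\Lambda$ up to finite kernels.
\end{Rtwo}
\begin{proof}
Let $\Gamma$ be such a group. Take a quasi-isometry $\varphi:\Gamma\to\Op$ and a quasi-inverse $\psi$. For $\gamma\in\Gamma$, the maps $p\mapsto\varphi(\gamma\psi(p))$ are quasi-isometries of $\Op$ with common constants. By Theorem~\ref{main}, each of them is uniformly close to a unique $\rho(\gamma)\in\Aut(\Delta)$. By uniqueness, $\rho$ is a homomorphism. The point $\rho(\gamma)\varphi(1)$ is uniformly close to $\varphi(\gamma)$, so the action of $\Gamma$ on $\Op$ is proper and cobounded. Hence both $\Gamma$ and $\Lambda$ map with finite kernel onto finite-index subgroups of $\Aut(\Delta)$.
\end{proof}

\begin{Rthree}
Two hyperbolic twin lattices are quasi-isometric if and only if their twin buildings are isomorphic.
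\end{Rthree}
\begin{proof}
By Proposition~\ref{prop lattice}(ii), the two lattices are quasi-isometric exactly when $\Op$ and $\Op'$ are. An isomorphism $\Delta\to\Delta'$ induces an isometry $\Op\to\Op'$. The converse is Theorem~\ref{main}.
\end{proof}

\end{document}
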